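\documentclass[oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{mathrsfs}
\usepackage[hidelinks]{hyperref}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\SL}{\mathscr{L}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\FU}{\mathfrak{U}}
\newcommand{\TT}{\widetilde{T}}
\newcommand{\Pbar}{\overline{\mathcal{P}}}
\newcommand{\pH}{{}^p\mathcal{H}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
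\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Tannakian monodromy and difference equations]{Tannakian monodromy groups of exponential sums and Galois groups of difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the geometric Tannakian monodromy group of a family of exponential sums parametrized by the characters of a torus, whenever the family is defined over a finitely generated ring of characteristic zero and we stay outside a proper closed subset of its spectrum. It is an explicit normal subgroup of the Galois group of the difference equations satisfied by the corresponding Mellin integrals. In particular, it is independent of the additive character, and the derived group of its identity component is independent of the characteristic. No assumption of purity, semisimplicity or non-degeneracy is needed.
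\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
An exponential sum which depends on a multiplicative character is a finite analogue of a Mellin integral, and each of the two comes with an algebraic group. The group of the sum is its Tannakian monodromy group. It is defined by the convolution of perverse sheaves \cite{GL}, and it governs the distribution of the sum as the character varies \cite{KatzCE, FFK, ZurEqui}. The group of the integral is the Galois group of its contiguity relations in the sense of \cite{vdPS}. In this article we compute the first group from the second.

Let $R \subset \BC$ be a finitely generated ring and $T = \BG_m^r$. Consider a smooth separated $R$-scheme $X$ of finite type and relative dimension $d$, with morphisms $f \colon X \to \BG_a$ and $g \colon X \to T$. The sums and the integrals in question are
\[
\sum_{x \in X(k)} \psi(f(x))\chi(g(x)) \qquad\text{and}\qquad \int e^{f} g_1^{s_1}\cdots g_r^{s_r}\,\omega .
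\]
Here $R \to k$ is a morphism to a finite field, $\psi$ is a non-trivial additive character of $k$, and $\chi$ runs through the characters of $T(k)$. Fix a degree $j$. On the side of the sums we have the perverse sheaf
\[
N_{k,\psi} := \pH^j(g_! f^*\SL_\psi)
\]
on $T_{\overline{k}}$, and we write $G_{k,\psi}$ for its geometric Tannakian monodromy group. On the side of the integrals we have the holonomic $D$-module $\mathcal{H}^{j-d}(g_!(\mathcal{O}_X, \mathrm{d} + \mathrm{d}f))$ on $T_\BC$. Its Mellin transform $M$ is a vector space of finite dimension $n$ over $\BC(s_1, \ldots, s_r)$, on which the shifts $s_i \mapsto s_i + 1$ act semilinearly. Let $G \subset \GL_n$ be the Galois group of this difference module.

For example, take $X = T = \BG_m$, $g(x) = x$ and $f(x) = x - 1/x$. The sums are those of Evans, and $G_{k,\psi} = \mathrm{SL}_2$ by \cite[Ch.~14]{KatzCE}. The integrals satisfy the Bessel recurrence $y(s+1) + sy(s) + y(s-1) = 0$, whose group is also $\mathrm{SL}_2$. The two groups do not always agree, however. If $X$ is a point and $g = 2$, then the sum is $\chi(2)$ and the integral is $2^s$. In this case $G = \BG_m$, while $G_{k,\psi}$ is cyclic of the same order as $2 \in k^*$.

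How the groups vary with the characteristic is among the questions raised by Katz in \cite[Ch.~29]{KatzCE}, and the parallel with difference equations appears among the open problems at the end of \cite{FFK}. Control of this variation is needed to apply equidistribution theorems over fields of growing characteristic, see \cite[Thm.~28.1]{KatzCE} and, for $r > 1$, \cite{BS}. The closest earlier results are the following. For ordinary monodromy groups, Katz compared one-parameter Fourier transforms with differential equations \cite[Thm.~14.10]{KatzESDE}. For Tannakian monodromy groups, he computed many families case by case in \cite{KatzCE}. Zurbuchen \cite{ZurG2} settled Katz's $G_2$-family in large characteristic by showing that its fourth moment does not depend on $\psi$. Specialization theorems for Tannakian groups are proved in \cite{Kraemer, CL}, but they do not apply to $N_{k,\psi}$, because $\SL_\psi$ has no $\ell$-adic counterpart in characteristic zero.

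We show that the example $2^s$ accounts for the whole difference between the two groups. Let $\Pi \subset T(\BC)$ be the group of points $a$ such that the rank one module of $a^s$ lies in the Tannakian category generated by $M$. Each $a \in \Pi$ defines a character $\kappa_a$ of $G$. The group $\Pi$ is finitely generated, and we enlarge $R$ so that $\Pi \subset T(R)$.

\begin{theorem*}[Theorem \ref{THM_Main}]
There exists a non-zero $c \in R$ such that, for every morphism $R[1/c] \to k$ to a finite field and every non-trivial additive character $\psi$ of $k$, the group $G_{k,\psi}$ is conjugate in $\GL_n$ to
\[
\{\gamma \in G : \kappa_a(\gamma) = 1 \text{ for all } a \in \Pi \text{ which map to } 1 \in T(k)\}.
\]
\end{theorem*}

Thus $G_{k,\psi}$ contains the derived group and the unipotent radical of $G$, and it equals $G$ if $\Pi$ is finite. The theorem can be used in both directions. Corollary \ref{COR_Equi} deduces an equidistribution law over the fields $\BF_p$, as $p \to \infty$, from a hypothesis on $G$ alone. Corollary \ref{COR_G2} gives explicit difference equations with Galois group $G_2$.

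The element $c$ is not effective, since the proof passes through an ultraproduct. We say nothing about the excluded characteristics, and we do not determine the arithmetic Tannakian monodromy group in general.

Both $N_{k,\psi}$ and $M$ are realizations of one perverse sheaf on $T \times \BG_a$ in characteristic zero. This way of encoding exponentials goes back to \cite[Ch.~12]{KatzESDE} and \cite{KS}; relative versions are developed in \cite{GPL, Virk}. The uniformity of the Fourier transform \cite{KatzSE, KL} shows that spaces of morphisms have the same dimension in all realizations (Proposition \ref{PROP_Hom}); the constancy of the fourth moment in \cite{ZurG2} is a statement of this type. Our main step is to deduce a theorem of the fixed part modulo negligible objects (Theorem \ref{THM_FixedPart}). It implies that an ultraproduct of the groups $G_{k,\psi}$ is Zariski dense in $G$, which determines these groups up to tori. The tori are then handled with the classification of hypergeometric sheaves by Gabber and Loeser.

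\begin{center}
\textbf{Notation:}
\end{center}
\begin{itemize}
\item $\ell$: a prime which is invertible in $R$. We identify $\overline{\mathbb{Q}}_\ell$ with $\BC$.
\item $K$: the algebraic closure in $\BC$ of the fraction field of $R$.
\item $v$: a \textit{place}. By this we mean a valuation ring $\mathcal{O}_v \supset R$ of $K$ whose residue field $k_v$ is algebraic over a finite field, together with a non-trivial additive character $\psi$ of a finite subfield of $k_v$. Every pair $(R \to k, \psi)$ comes from a place.
\item A statement holds for \textit{almost all} $v$ if there is a non-zero $c \in R$ such that it holds whenever $c \in \mathcal{O}_v^*$. A finitely generated subring of $K$ lies in $\mathcal{O}_v$ for almost all $v$. Hence a point $a \in T(K)$ has a reduction $\overline{a} \in T(k_v)$ for almost all $v$.
\item $\TT := T \times \BG_a$, with projection $\pi \colon \TT \to T$. We allow $r = 0$. A morphism of tori and its product with $\BG_a$ are denoted by the same letter. In particular, $i$ denotes both $\{1\} \to T$ and $\BG_a \to \TT$.
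\item All functors are derived. Holonomic $D$-modules are also called perverse.
\item On a commutative group with group law $\mu$, we put $A * B := \mu_*(A \boxtimes B)$ and $A *_! B := \mu_!(A \boxtimes B)$. We write $A^\vee$ for the pullback of the Verdier dual of $A$ by the inversion, and $\delta_x$ for the skyscraper at $x$.
\item $\langle A \rangle$: the Tannakian category generated by $A$.
\item $G^u$: the subgroup generated by the unipotent elements of a complex linear algebraic group $G$. The quotient $G^0/G^u$ is a torus.
\end{itemize}

\section{The exponential complexes}
We begin with the convolution categories. For $\ell$-adic complexes, and for holonomic complexes, on a commutative algebraic group we have $(A *_! B)^\vee \cong A^\vee * B^\vee$ and an adjunction
\begin{equation}\label{EQ_Adj}
\Hom(A *_! B, C) \cong \Hom(A, B^\vee * C).
\end{equation}
Given a Serre subcategory of perverse objects, we can divide the derived category by the complexes with perverse cohomology in this subcategory. The quotient has a $t$-structure whose heart is the Serre quotient \cite[Prop.~3.6.1]{GL}. Adjoint functors which preserve the subcategories being divided out induce adjoint functors on the quotients.

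\begin{theorem}\label{THM_Conv}
Consider either $\ell$-adic complexes on $T_{k_v}$ or holonomic complexes on $T_\BC$.
\begin{enumerate}
\item A perverse object $N$ satisfies $\chi(T, N) \geq 0$. Call a complex \emph{negligible} if all its perverse cohomology objects have Euler characteristic zero.
\item Negligible complexes are stable under $\vee$, and under $*$ and $*_!$ with arbitrary complexes. The product $*$ is $t$-exact on the quotient. It makes the heart $\Pbar$ of the quotient a Tannakian category with unit $\delta_1$, in which $N$ has dimension $\chi(T, N)$.
\item For $D$-modules, put $s_i := -x_i \partial_{x_i}$. The Mellin transform $N \mapsto \BC(s) \otimes_{\BC[s]} N$ is a tensor equivalence from $\Pbar$ to the category of finite-dimensional difference modules over $\BC(s)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The $\ell$-adic case is \cite[Sec.~3.4--3.7]{GL}. For $D$-modules, the Mellin transform is exact and essentially surjective \cite[Thm.~1.2.1]{LS}, and its dimension is $\chi(T, N)$, see \cite{LS2, BBKP}. A difference submodule of the Mellin transform of $N$ comes from its preimage in $N$. Applying this to graphs gives full faithfulness on $\Pbar$. The relative de Rham complex of $\mu$ is a Koszul complex, which identifies $N * N'$ with $N \otimes^L_{\BC[s]} N'$. This proves the assertions on $*$. Duality commutes with the Ore localization at $\BC[s] \smallsetminus \{0\}$. Hence $\vee$, and therefore $*_!$, preserves negligible complexes.
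\end{proof}

The Tannakian group of $N \in \Pbar$ is its geometric Tannakian monodromy group in the first case, and the Galois group of its Mellin transform in the second.

\begin{definition}
Let $Z$ be a $K$-variety. A \textit{standard complex} on $Z$ is an $\ell$-adic complex $h_*\BC$, where $Y$ is smooth and $h \colon Y \to Z$ is projective. Let $D(Z)$ be the category generated by the standard complexes under shifts, cones and direct summands.
\end{definition}

By resolution of singularities, $D(Z)$ is also generated by the complexes $h_!\BC$ for arbitrary morphisms $h$ of varieties. The two descriptions show that these categories are stable under duality and the six operations. By the decomposition theorem \cite[6.2.5]{BBD}, they are stable under perverse truncations and perverse subquotients. All complexes on $K$-varieties are taken in these categories from now on.

Let $Z$ be a product of copies of $\BG_m$ and $\BG_a$. The Riemann--Hilbert correspondence gives a $t$-exact functor $\rho_{\dR}$ from $D(Z)$ to holonomic complexes on $Z_\BC$, which commutes with all operations. Nearby cycles over $\mathcal{O}_v$ give a functor $\rho_v$ from $D(Z)$ to $\ell$-adic complexes on $Z_{k_v}$. It is $t$-exact, commutes with duality and $\boxtimes$, and sends the generic fiber of a universally locally acyclic complex to its special fiber \cite[Thms.~1.7 and 1.9]{HS}.

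If $\varphi$ is a $K$-morphism between such varieties, then the natural maps $\rho_v\varphi_* \to \varphi_*\rho_v$ and $\varphi^*\rho_v \to \rho_v\varphi^*$ are isomorphisms on any given object for almost all $v$. Indeed, it suffices to check this on a standard complex. Such a complex extends over a finitely generated subring of $K$, and we apply generic base change and generic local acyclicity \cite[Th.~finitude, 1.9 and 2.13]{SGA}.

\begin{definition}
The \textit{realizations} of $A \in D(\TT)$ are
\[
E_v(A) := \pi_*(\rho_v(A) \otimes \SL_\psi), \qquad E_{\dR}(A) := \pi_*(\rho_{\dR}(A) \otimes e^x),
\]
where $\SL_\psi$ and the connection $e^x := (\mathcal{O}, \mathrm{d} + \mathrm{d}x)$ are pulled back from $\BG_a$. We write $E$, $\rho$ and $\SL$ to treat both cases at once. \textit{A statement about $E$ is asserted for $E_{\dR}$, and for $E_v$ for almost all $v$.} The exceptional places may depend on the finitely many objects and morphisms in the statement.
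\end{definition}

\begin{remark}\label{REM_Geometric}
In the situation of the introduction, put $A := \pH^j((g,f)_!\BC)$. By the next proposition and generic local acyclicity, $E_v(A) = N_{k,\psi}$ for almost all $v$, and the Mellin transform of $E_{\dR}(A)$ is $M$. The same applies with $g_*$ in place of $g_!$.
\end{remark}

For a perverse sheaf $C$ on $\BG_a$ with generic stalk $C_\eta$, define $\rk(C) := \chi(\BG_a, C) - \chi(C_\eta)$. The following proposition is essentially known, see \cite{KatzSE, KL} for $E_v$ and \cite{Virk} for $E_{\dR}$. We include a proof in the form that we need.

\begin{proposition}\label{PROP_Real}
Let $A \in D(\TT)$.
\begin{enumerate}
\item The map $\pi_!(\rho(A) \otimes \SL) \to E(A)$ is an isomorphism. The functor $E$ is $t$-exact and commutes with $\vee$.
\item The functor $E$ commutes with $q_*$, $q_!$, $q^*$ and $q^!$ for a morphism of tori $q$. It is symmetric monoidal for $*$ and commutes with $*_!$.
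\item If $A$ is a simple perverse sheaf, then $E(A)$ is semisimple.
\item If $r = 0$ and $A$ is perverse, then $\dim E(A) = \rk(A)$.
\item Let $r = 1$. There is a finite set $\Sigma \subset K^*$ such that, for almost all $v$, the cohomology sheaves of $E_v(A)$ are lisse outside the reduction of $\Sigma$. Their total rank is bounded independently of $v$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose first that $A = h_*\BC$ is standard. Choose an open immersion $\iota \colon Y \to \overline{Y}$ into a smooth variety which is projective over $T \times \mathbb{P}^1$, such that $Y$ is the preimage of $\TT$ and $\Delta := \overline{Y} \smallsetminus Y$ is a strict normal crossings divisor. The $\BG_a$-coordinate $f$ of $h$ has a pole along each component of $\Delta$. For almost all $v$, this situation has good reduction and the orders of the poles are invertible in $k_v$. Near a point of $\Delta$ we then have $f = x_1^{-m_1} \cdots x_b^{-m_b}$ in suitable \'etale coordinates. We claim that
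\begin{equation}\label{EQ_Clean}
\iota_! f^*\SL \cong \iota_* f^*\SL .
\end{equation}
In the $\ell$-adic case, the stalk of the right side at a point of $\Delta$ is $R\Gamma(I, \Psi \otimes \SL_\psi)$, where $I$ is the inertia group at $\infty$ and $\Psi$ is the stalk of the nearby cycles of $1/f$. Wild inertia acts trivially on the cohomology of $\Psi$ by \cite[Satz~2.23]{RZ}, and non-trivially on $\SL_\psi$ for every $\psi$. So the stalk vanishes. For $D$-modules, the identity $x_1\partial_{x_1}(x^u e^f) = (u_1 - m_1 f)x^u e^f$ shows that every section $x^u e^f$ with $u \in \BZ^b$ generates $\iota_* f^*\SL$. Thus $\iota_* = \iota_{!*}$ on $f^*\SL$. The same holds for $-f$, and duality gives \eqref{EQ_Clean}.

As $\overline{Y} \to T$ is proper, \eqref{EQ_Clean} proves the first assertion of (1) for standard complexes, and hence for all $A$. Since $\pi$ is affine, $\pi_!$ is left $t$-exact and $\pi_*$ is right $t$-exact. Duality exchanges these functors and replaces $\SL$ by its inverse, which the inversion of $\BG_a$ turns back into $\SL$. This proves (1). The compatibilities with $q_*$, $q^!$ and $*$ follow from those of $\rho$, base change, the K\"unneth formula and $\SL(x+y) = \SL(x) \boxtimes \SL(y)$. The rest of (2) follows by applying $\vee$.

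By \eqref{EQ_Clean}, the realization of a standard complex is, up to shifts, the direct image of an intermediate extension of $f^*\SL$ under a projective morphism. It is therefore a direct sum of shifted simple perverse objects. This is \cite[5.4.5 and 5.3.8]{BBD} for $E_v$, by purity. For $E_{\dR}$ it is Mochizuki's decomposition theorem for projective direct images of semisimple holonomic $D$-modules \cite[Thm.~1.4.1]{Mochizuki}. A simple perverse sheaf in $D(\TT)$ is a summand of a shifted standard complex, so (3) follows.

In (4), the complex $\rho(A)$ has the same Euler characteristic and generic rank as $A$. It is regular, respectively tame, at $\infty$; for $\rho_v$ this follows from the tameness of $\Psi$. Since $\SL$ has slope one at $\infty$, the claim is Deligne's index formula, respectively the Grothendieck--Ogg--Shafarevich formula.

For (5) we may assume that $A$ is standard. Choose $\Sigma$ so that $\overline{Y}$ and all intersections of components of $\Delta$ are smooth over $T \smallsetminus \Sigma$. This persists for almost all $v$. Over this open set, the local form of $f$ shows that $\iota_! f^*\SL_\psi$ is \'etale locally a constant family. Hence it is locally acyclic, and its proper direct image is lisse. The rank can be read off at the reduction of a fixed point outside $\Sigma$, where (4) applies.
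\end{proof}

\section{Morphisms and the fixed part}
In this section we construct a Tannakian category in characteristic zero which maps to all the categories $\Pbar$. We then show that it detects the trivial subobjects in every realization. For perverse sheaves $A$ and $B$ on $\TT$, define perverse sheaves on $\BG_a$ by
\[
h^m(B, A) := \pH^m(i^!(B^\vee * A)).
\]
For $a \in T(K)$, the sheaf $h^0(\delta_{(a,0)}, A)$ is the largest subobject of $A$ supported on $\{a\} \times \BG_a$.

\begin{proposition}\label{PROP_Hom}
We have $\dim \Hom(E(B), E(A)[m]) = \rk h^m(B, A)$. The integer $\chi(T, E(A))$ is independent of $E$.
\end{proposition}
\begin{proof}
By \eqref{EQ_Adj} and Proposition \ref{PROP_Real},
\[
R\Hom(E(B), E(A)) \cong i^!(E(B)^\vee * E(A)) \cong E(i^!(B^\vee * A)).
\]
Similarly, $R\Gamma(T, E(A))$ is the realization of the direct image of $A$ on $\BG_a$. Both claims now follow from parts (1) and (4) of that proposition.
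\end{proof}

\begin{definition}
A complex $A \in D(\TT)$ is \textit{null} if $E_{\dR}(A) = 0$, and \textit{negligible} if $E_{\dR}(A)$ is negligible. Let $D'$ and $\overline{D}$ be the quotients of $D(\TT)$ by the null and by the negligible complexes. Let $\CU$ be the heart of $\overline{D}$. An object of $\CU$ is \textit{constant} if it is isomorphic to $i_*C$ for a perverse sheaf $C$ on $\BG_a$.
\end{definition}

By Proposition \ref{PROP_Hom}, $A$ is negligible if and only if $E(A)$ is. Theorem \ref{THM_Conv} and Proposition \ref{PROP_Real} show that the adjunction \eqref{EQ_Adj} descends to $D'$ and to $\overline{D}$, and that the adjunction $(i_*, i^!)$ descends to the quotients by null complexes. They also show that $(\CU, *)$ is an abelian tensor category and that $E \colon \CU \to \Pbar$ is an exact faithful tensor functor. It sends $i_*C$ to a sum of $\rk(C)$ copies of $\delta_1$.

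\begin{proposition}\label{PROP_Rigid}
The category $\CU$ is Tannakian.
\end{proposition}
\begin{proof}
We have to show that an object $A$ has a dual. The abelian tensor category generated by $A$ and $A^\vee$ maps to a finitely generated Tannakian category of difference modules, so it has a fiber functor over $\BC$. It is therefore the category of representations of an affine monoid scheme $\mathbf{M}$, acting faithfully on the fiber of $A \oplus A^\vee$ \cite[Sec.~2]{DM}.

Let $B$ be a simple constituent of $A \oplus A^\vee$ in $\CU$, and let $V$ and $W$ be the fibers of $B$ and $B^\vee$. By \eqref{EQ_Adj} in $\overline{D}$, the identity of $B$ gives a non-zero invariant tensor in $W \otimes V$. Let $V' \subset V$ be the image of the corresponding map $W^* \to V$. For a point $\gamma$ of $\mathbf{M}$ with values in a $\BC$-algebra $S$, invariance gives $V'_S \subset \gamma(V'_S)$. This is an equality, because $V'_S$ is a free direct summand of $V_S$ and $\gamma(V'_S)$ has $\dim V'$ generators. So $V'$ is a non-zero subrepresentation. It follows that $V' = V$ and that $\gamma$ is invertible on $V$. Thus $\mathbf{M}$ is a closed submonoid of a general linear group, and hence a group.
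\end{proof}

The realization of a simple sheaf need not be simple. The next two lemmas show that its constituents are nevertheless either all negligible or all non-negligible.

\begin{lemma}\label{LEM_Eval}
Let $A$ and $B$ be perverse sheaves on $\TT$ and $C := h^0(B, A)$. There is a morphism $w \colon i_*C \to B^\vee * A$ in $D'$ with the following property. If $C' \subset C$ and $\rk(C') > 0$, then the adjoint $i_*C' *_! B \to A$ of the restriction of $w$ is a non-zero morphism in the heart of $D'$.
\end{lemma}
\begin{proof}
The sheaves $h^m(B, A)$ with $m < 0$ are null by Proposition \ref{PROP_Hom}. Modulo null complexes, truncation therefore gives a morphism $C \to i^!(B^\vee * A)$ which is the identity on $\pH^0$. Let $w$ be its adjoint. The restriction to $C'$ is non-zero, so its adjoints are non-zero. The realization of $i_*C' *_! B$ is a sum of copies of $E(B)$, so this complex lies in the heart of $D'$.
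\end{proof}

\begin{lemma}\label{LEM_AllOrNone}
Let $B$ be a simple perverse sheaf on $\TT$ which is not negligible. Then $E(B)$ has no negligible constituent.
\end{lemma}
\begin{proof}
Apply Lemma \ref{LEM_Eval} with $A = B$. The image of $w$ in $\overline{D}$ is a morphism in $\CU$, and its kernel is $i_*C'$ for some $C' \subset C$. Suppose $\rk(C') > 0$. Then $i_*C' *_! B \to B$ is an epimorphism in the heart of $D'$, because it is non-zero and $B$ is simple. Hence it is an epimorphism in $\CU$. It is also zero in $\CU$, since its adjoint is. This contradicts $B \neq 0$ in $\CU$. So $w$ is a monomorphism in $\CU$.

Put $N := E(B)$. Applying $E$ to $w$, and using \eqref{EQ_Adj} and Proposition \ref{PROP_Hom}, we get
\[
\dim \End_{\Pbar}(N) = \dim \Hom_{\Pbar}(\delta_1, N^\vee * N) \geq \rk(C) = \dim \End(N).
\]
The object $N$ is semisimple by Proposition \ref{PROP_Real}. The right side is thus the sum of the squares of the multiplicities of all its simple constituents. The left side is the same sum over the non-negligible constituents. Hence there are no others.
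\end{proof}

\begin{theorem}\label{THM_FixedPart}
Every $A \in \CU$ has a constant subobject $A_0$ such that $E(A_0)$ is the largest trivial subobject of $E(A)$ in $\Pbar$.
\end{theorem}
\begin{proof}
Represent $A$ by a perverse sheaf, and divide it by its largest negligible subobject. Then $A$ has no non-zero negligible subobject. We claim that the same holds for $E(A)$.

Suppose that $S \subset E(A)$ is simple and negligible. Then $S$ is a constituent of $E(B)$ for some simple constituent $B$ of $A$, and $B$ is negligible by Lemma \ref{LEM_AllOrNone}. Since $E(B)$ is semisimple, $S$ is a quotient of it, and so $\Hom(E(B), E(A)) \neq 0$. By Proposition \ref{PROP_Hom} and Lemma \ref{LEM_Eval}, there is a non-zero morphism $i_*C *_! B \to A$ in the heart of $D'$. Its source is negligible. Its image therefore lifts to a non-zero negligible subobject of $A$. This contradiction proves the claim.

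The claim and the simplicity of $\delta_1$ give $\Hom_{\Pbar}(\delta_1, E(A)) = \Hom(\delta_1, E(A))$. By Proposition \ref{PROP_Hom}, this space has dimension $\rk(C_0)$, where $C_0 := h^0(\delta_{(1,0)}, A)$. Hence the subobject $A_0 := i_*C_0$ has the required property.
\end{proof}

\section{Ultraproducts and the Galois group}
The exceptional places in Theorem \ref{THM_FixedPart} depend on the object, whereas a Tannakian group involves infinitely many objects. To treat them together, let $\FU$ be an ultrafilter on the set of places which contains the sets $\{v : c \in \mathcal{O}_v^*\}$ for all non-zero $c \in R$. The ultrapower $L := \prod_\FU \BC$ is an algebraically closed field. We need a result on algebraic groups, which is proved in Section \ref{SEC_Dense}.

\begin{proposition}\label{PROP_Dense}
Let $H \subset \mathbf{G}$ be complex linear algebraic groups.
\begin{enumerate}
\item Let $F$ be an algebraically closed extension of $\BC$ and $\Gamma \subset H(F)$ a subgroup. Suppose that, for every representation $W$ of $\mathbf{G}$, each $\Gamma$-invariant vector in $W_F$ is $H$-invariant. Suppose also that $\Gamma$ acts semisimply on $W_F$ if $W$ is irreducible. Then $\Gamma$ is Zariski dense in $H_F$.
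\item Let $H_v \subset H$ be closed subgroups such that $\prod_\FU H_v(\BC)$ is Zariski dense in $H_L$. Then $H^u \subset H_v$ for $\FU$-almost all $v$.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{THM_Ultra}
Let $A \in \CU$. Let $G$ and $G_v$ be the Tannakian groups of $E_{\dR}(A)$ and $E_v(A)$. For $\FU$-almost all $v$ there are closed embeddings $G_v \subset G$ with the following properties.
\begin{enumerate}
\item We have $G^u \subset G_v$.
\item Let $B \in \langle A \rangle$. For $\FU$-almost all $v$, the representation $E_v(B)$ of $G_v$ is the restriction of the representation $E_{\dR}(B)$ of $G$.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose a fiber functor on $\langle E_{\dR}(A) \rangle$ and let $\omega$ be its composition with $E_{\dR}$. Let $\mathbf{G}$ be the Tannakian group of $(\langle A \rangle, \omega)$, so that $G \subset \mathbf{G}$. Let $H \subset \mathbf{G}$ be the subgroup which acts trivially on all constant objects of $\langle A \rangle$. Constant objects have trivial realizations, so $G \subset H$. By Theorem \ref{THM_FixedPart} and Proposition \ref{PROP_Real}~(3), the group $G(\BC)$ satisfies the hypotheses of Proposition \ref{PROP_Dense}~(1). Hence $G = H$.

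Now choose fiber functors $\omega_v$ on $\langle E_v(A) \rangle$, and define
\[
\omega_\FU(B) := \prod\nolimits_\FU \omega_v(E_v(B)) \qquad \text{for } B \in \langle A \rangle.
\]
Each axiom of an exact tensor functor involves only finitely many objects and morphisms. So $\omega_\FU$ is a fiber functor over $L$. As $L$ is algebraically closed, there is an isomorphism $\omega_\FU \cong \omega \otimes L$ by \cite[Thm.~3.2]{DM}. The group $\Gamma := \prod_\FU G_v(\BC)$ acts on $\omega_\FU$ by tensor automorphisms, faithfully on $A$ and trivially on constant objects. This gives $\Gamma \subset H(L)$.

By \L o\'s's theorem, the $\Gamma$-invariants in $\omega_\FU(B)$ are the ultraproduct of the $G_v$-invariants. Likewise, the $\Gamma$-stable subspaces are the ultraproducts of $G_v$-stable subspaces. Theorem \ref{THM_FixedPart} and Proposition \ref{PROP_Real}~(3) therefore show that $\Gamma$ also satisfies the hypotheses of Proposition \ref{PROP_Dense}~(1). Thus $\Gamma$ is dense in $H_L = G_L$.

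For each $B$, represent $\omega_\FU(B) \cong \omega(B) \otimes L$ by isomorphisms $\omega_v(E_v(B)) \cong \omega(B)$. For $B = A$ these embed $G_v$ into $\GL(\omega(A))$. Since $\Gamma \subset G(L)$, \L o\'s's theorem gives $G_v \subset G$ for $\FU$-almost all $v$. It also gives (2), because the isomorphism for $B$ is $\Gamma$-equivariant. Finally, (1) follows from Proposition \ref{PROP_Dense}~(2).
\end{proof}

\section{Determination of the Tannakian monodromy group}
It remains to decide which characters of $G^0$ are trivial on $G_v \cap G^0$. We recall the classification of the objects of dimension one over $k_v$. For a tame character $\alpha$ of $\BG_m$, put $\mathscr{H}_\alpha := (\SL_\psi \otimes \SL_\alpha)[1]$. For each one-dimensional subtorus of $T$, fix an isomorphism $e$ from $\BG_m$ onto it.

\begin{theorem}[{\cite[Thm.~8.6.1]{GL}, \cite[Thms.~8.4.2, 8.5.3 and 8.9.1]{KatzESDE}}]\label{THM_Hyp}
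Let $N$ be a simple perverse sheaf on $T_{k_v}$ with $\chi(T, N) = 1$. In $\Pbar$, it is in a unique way the product of a skyscraper $\delta_x$ and finitely many powers $(e_*\mathscr{H}_\alpha)^{n_{e,\alpha}}$ with $n_{e,\alpha} \in \BZ$. Put
\[
\dv(N) := \sum n_{e,\alpha}[e, \alpha], \qquad \|N\| := \sum |n_{e,\alpha}|.
\]
If $r = 1$, then the generic rank of $N$ is at least $\|N\|/2$, and for every integer $m \neq 0$ we have $\dv([m]_*\mathscr{H}_\alpha) = \pm\sum_{\beta^m = \alpha}[\beta]$.
\end{theorem}

Thus $\dv$ is a homomorphism from the group of objects of dimension one to a free abelian group, and its kernel consists of the skyscrapers.

\begin{lemma}\label{LEM_Bound}
Let $B$ be a perverse sheaf on $\TT$ and $m \geq 1$. There is a constant $b$ such that, for almost all $v$, every constituent $N$ of $P := [m]_*E_v(B)$ with $\chi(T, N) = 1$ satisfies $\|N\| \leq b$.
\end{lemma}
\begin{proof}
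Let $q \colon T \to \BG_m$ be a coordinate, and write $q \circ e = [m_e]$. Modulo negligible complexes, $N$ is isomorphic to a $!$-convolution $Q$ of $\delta_x$, of sheaves $e_*\mathscr{H}_\alpha$ and of their duals. Let $\eta$ be a pro-$\ell$ character of the fundamental group of $T$. The functor $\Phi := q_!(- \otimes \SL_\eta)$ commutes with $*_!$ and preserves Euler characteristics. For $\eta$ outside a proper closed subset, it sends the finitely many perverse constituents of $P$ and $Q$ to perverse sheaves, by generic vanishing \cite[Cor.~2.3.2]{GL}. Then $\Phi(N)$ is a subquotient of $\Phi(P)$, and it agrees with $\Phi(Q)$ modulo negligible complexes. By Theorem \ref{THM_Hyp}, its non-negligible constituent has divisor
\[
\sum_{m_e \neq 0} \ \sum_\alpha \ \pm\, n_{e,\alpha} \sum_{\beta^{m_e} = \alpha \cdot e^*\eta} [\beta].
\]
If $e \neq e'$ and $m_e m_{e'} \neq 0$, then the cocharacter $m_{e'}e - m_e e'$ is non-zero. So no $\beta$ occurs twice in this sum when $\eta$ is generic. Hence the generic rank of $\Phi(P)$ is at least $\frac12\sum_{m_e \neq 0} |n_{e,\alpha}|$.

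This rank is, up to sign, the Euler characteristic of the generic stalk of $q_!P = [m]_*E_v(q_!B)$, because $\eta$ is residually trivial. It is bounded by Proposition \ref{PROP_Real}~(5). Each $e$ satisfies $m_e \neq 0$ for some coordinate $q$, and the lemma follows.
\end{proof}

\begin{lemma}\label{LEM_Punctual}
Let $B$ be a simple perverse sheaf on $\TT$ which is not supported on $\{a\} \times \BG_a$ for any $a \in T(K)$. Then no constituent of $E(B)$ is a skyscraper.
\end{lemma}
\begin{proof}
A constituent $\delta_x$ of $E(B)$ is a direct summand. For $E_{\dR}$ we have $x \in T(K)$, since the realization of a standard complex is defined over $K$. For $E_v$, the sheaf $\delta_{q(x)}$ is a summand of $E_v(q_*B)$ for each coordinate $q$. By Proposition \ref{PROP_Real}~(5), $x$ is then the reduction of a point in a finite subset of $T(K)$ which does not depend on $v$. In both cases $\delta_x = E(\delta_{(a,0)})$ for one of finitely many $a \in T(K)$. But $h^0(\delta_{(a,0)}, B) = 0$ by hypothesis, so $\Hom(\delta_x, E(B)) = 0$ by Proposition \ref{PROP_Hom}. This is a contradiction.
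\end{proof}

We can now prove the main theorem. It contains the theorem of the introduction by Remark \ref{REM_Geometric}.

\begin{theorem}\label{THM_Main}
Let $A \in D(\TT)$ be perverse, and let $G \subset \GL_n$ be the Galois group of the Mellin transform of $E_{\dR}(A)$. Let $\Pi$ be the group of $a \in T(\BC)$ with $\delta_a \in \langle E_{\dR}(A) \rangle$, and let $\kappa_a$ be the character of $G$ defined by $\delta_a$. Then $\Pi$ is a finitely generated subgroup of $T(K)$. For almost all $v$, the geometric Tannakian monodromy group $G_v$ of $E_v(A)$ is conjugate in $\GL_n$ to
\[
\bigcap_{a \in \Pi,\ \overline{a} = 1} \ker(\kappa_a).
\]
\end{theorem}
\begin{proof}
The map $a \mapsto \kappa_a$ embeds $\Pi$ into the character group of $G$, so $\Pi$ is finitely generated. Each $\delta_a$ with $a \in \Pi$ is a constituent of $E_{\dR}(B)$ for some simple $B$. Hence $\Pi \subset T(K)$ by Lemma \ref{LEM_Punctual}.

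Every irreducible representation of $G/G^0$ is of the form $\kappa_\zeta$ with $\zeta \in \Pi$ of finite order. Indeed, the algebra of functions on $G/G^0$ corresponds to a finite \'etale $\BC(s)$-algebra to which the shifts extend. Its branch divisor in $\BC^r$ is invariant under $\BZ^r$, and hence empty. The algebra is therefore split, and the shifts permute its primitive idempotents. Diagonalizing this permutation action proves the assertion. Put $m := |G/G^0|$.

Suppose that the theorem is false. Then there is an ultrafilter $\FU$ as in the previous section which contains the set of places where the conclusion fails. So it suffices to prove the conclusion for $\FU$-almost all $v$, and all statements about $v$ below are meant in this sense. Apply Theorem \ref{THM_Ultra} to the direct sum $A'$ of $A$ and the sheaves $\delta_{(a,0)}$, where $a$ runs through generators of $\Pi$. The group of $E_{\dR}(A')$ is still $G$. As $G$ acts faithfully on $E_{\dR}(A)$, part (2) of that theorem shows that the group of $E_v(A')$ is $G_v$. We obtain
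\[
G^u \subset G_v \subset G,
\]
and the restriction of $\kappa_a$ to $G_v$ is the object $\delta_{\overline{a}}$ for all $a \in \Pi$.

We claim that a character of $G^0$ which is trivial on $G_v \cap G^0$ is the restriction of some $\kappa_a$. The functor $[m]_*$ is an exact tensor functor on $\Pbar$. It induces a morphism $\varphi_v$ from the Tannakian group of $[m]_*E_v(A')$ to $G_v$. Since $[m]_*\delta_{\overline{\zeta}} = \delta_1$ whenever $\zeta^m = 1$, the image of $\varphi_v$ lies in $G_v \cap G^0$. A character $\lambda$ of $G^0$ thus gives an object $N_v(\lambda) := \lambda \circ \varphi_v$ of dimension one in $\Pbar$. Let $\Lambda_v$ be the kernel of the homomorphism $\lambda \mapsto \dv N_v(\lambda)$. It contains all characters which are trivial on $G_v \cap G^0$.

For each $\lambda$, choose a simple perverse sheaf $B_\lambda$ in $\langle A' \rangle$ such that $\lambda$ is a subquotient of the restriction of $E_{\dR}(B_\lambda)$ to $G^0$. For fixed $\lambda$, Theorem \ref{THM_Ultra}~(2) shows that $N_v(\lambda)$ is a constituent of $[m]_*E_v(B_\lambda)$. Apply Lemma \ref{LEM_Bound} with $\lambda$ in a basis of the character group of $G^0$. It shows that $\Lambda_v$ is the kernel of an integer matrix of bounded size with bounded entries. There are finitely many such matrices, so $\Lambda_v$ is equal to a fixed lattice $\Lambda$.

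Let $\lambda$ belong to a basis of $\Lambda$. Then $N_v(\lambda)$ is a skyscraper. Since $[m]$ is finite, some constituent of $E_v(B_\lambda)$ is a skyscraper. By Lemma \ref{LEM_Punctual}, the sheaf $B_\lambda$ is supported on some $\{a\} \times \BG_a$. Then $E_{\dR}(B_\lambda)$ is a non-zero sum of copies of $\delta_a$. Hence $a \in \Pi$ and $\lambda = \kappa_a|_{G^0}$. This proves the claim.

Let $G' := \bigcap_{a \in \Pi} \ker(\kappa_a)$. It lies in $G^0$ by the description of $G/G^0$. Since $G^0/G^u$ is a torus, $G_v \cap G^0$ is the intersection of the kernels of the characters of $G^0$ which are trivial on it. The claim therefore gives $G' \subset G_v$. The group $G/G'$ is diagonalizable with character group $\Pi$, so $G_v$ is cut out by those $\kappa_a$ which are trivial on it. Finally, $\kappa_a$ is trivial on $G_v$ if and only if $\delta_{\overline{a}} \cong \delta_1$, that is, if and only if $\overline{a} = 1$.
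\end{proof}

For the first application, take $R = \BZ[1/c]$ and $r = 1$ in the situation of the introduction. Choose a non-trivial additive character $\psi$ of each field $\BF_p$, and put
\[
H_{p,\chi} := H^j_c(X_{\overline{\BF}_p}, f^*\SL_\psi \otimes g^*\SL_\chi)
\]
for a character $\chi$ of $\BF_p^*$. The hypothesis below holds, for instance, when $G^u$ is $\mathrm{SL}_n$, $\mathrm{Sp}_n$, $\mathrm{SO}_n$ with $n$ odd, or $G_2 \subset \GL_7$.

\begin{corollary}\label{COR_Equi}
Suppose that $n \geq 2$, that $G^u$ is semisimple, and that its normalizer in $\GL_n$ is $\BG_m \cdot G^u$. Then $\dim H_{p,\chi} = n$ for large $p$ and all but a bounded number of $\chi$. As $p \to \infty$, the numbers
\[
|\Tr(\Fr_p | H_{p,\chi})| \, / \, |\det(\Fr_p | H_{p,\chi})|^{1/n}
\]
equidistribute for the law of $|\Tr|$ on a maximal compact subgroup of $G^u$.
\end{corollary}
\begin{proof}
The hypothesis forces $G^u$ to act irreducibly. By Theorem \ref{THM_Main}, the sheaf $N_{\BF_p,\psi}$ has exactly one non-negligible geometric constituent $N$ for large $p$. It descends to a simple constituent over $\BF_p$, which is pure. We twist it to weight zero. The perverse cohomology sheaves of $g_!f^*\SL_\psi$ have bounded generic rank by Proposition \ref{PROP_Real}~(5). Discard the boundedly many $\chi$ whose inverse occurs in their local monodromy at $0$ or $\infty$. For the other characters, $H_{p,\chi}$ is $H^0_c(\BG_m, N \otimes \SL_\chi)$ up to the twist.

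The arithmetic group of $N$ normalizes the geometric one \cite[Thm.~6.1]{KatzCE}. Hence it normalizes $G^u$ and lies in $\BG_m \cdot G^u$. Let $P$ be the middle convolution of $N$ and $N^\vee$. Both of its Tannakian monodromy groups are equal to the image of $G^u$ in $\GL(\End(\BC^n))$. Its generic rank, and so its number of bad characters, is bounded by Proposition \ref{PROP_Real}~(5) applied to $A * A^\vee$, with $A$ as in Remark \ref{REM_Geometric}. Under these conditions, \cite[Thm.~28.1]{KatzCE} says that the Frobenius classes of $P$ equidistribute in a compact form of this image as $p \to \infty$. Their traces are the squares of the numbers in the statement.
\end{proof}

For the second application, let $a \in \BC^*$, and let $X \subset \BG_m^8$ be given by $x_1 \cdots x_7 = ax_8$. Put $f = x_1 + \cdots + x_7 - x_8$ and $g = x_4x_5/(x_6x_7)$.

\begin{corollary}\label{COR_G2}
For every $a \in \BC^*$, the Mellin transform of $\mathcal{H}^0(g_!(x_8^{1/2}e^f))$ has dimension $7$ and Galois group $G_2$.
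\end{corollary}
\begin{proof}
Take $R = \BZ[1/2\ell, a^{\pm 1}]$ and $A = \pH^7((g,f)_!\mathscr{K})$, where $\mathscr{K}$ is the local system of $x_8^{1/2}$. Then $E_v(A)$ agrees in $\Pbar$ with the sheaf $N(\overline{a}, k)$ of \cite[Ch.~25 and 27]{KatzCE}. Its group is $G_2 \subset \GL_7$ in all large characteristics by \cite[Thm.~5.2]{ZurG2}. If $\Pi$ contained a point $b \neq 1$, then $\kappa_b$ would be non-trivial on $G_v$ for almost all $v$ by Theorem \ref{THM_Main}. As $G_2$ has no non-trivial character, $\Pi$ is trivial, and so $G = G_v$.
\end{proof}

\section{Dense subgroups}\label{SEC_Dense}
We now prove Proposition \ref{PROP_Dense}. Its first part is a variant of the exactness criterion in \cite[Thm.~A.1]{EHS}. The second part rests on the following result of Hrushovski.

\begin{lemma}[{\cite[Cor.~3.7]{Hrushovski}, \cite[Prop.~B.14]{Feng}}]\label{LEM_Envelope}
For every $n$ there is an integer $d(n)$ with the following property. Every closed subgroup $J \subset \GL_n$ over $\BC$ is contained in a closed subgroup $\widetilde{J}$ which is defined by polynomials of degree at most $d(n)$ and satisfies $\widetilde{J}^u \subset J$.
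\end{lemma}

\begin{proof}[Proof of Proposition \ref{PROP_Dense}]
Embed $\mathbf{G}$ into some $\GL_n$. For (1), Chevalley's theorem gives a representation $W$ of $\GL_n$ and a non-zero vector $w \in W_F$ such that the Zariski closure of $\Gamma$ is the stabilizer of the line $Fw$. Let $\theta$ be the character by which $\Gamma$ acts on this line. It is a subquotient of $W'_F$ for some irreducible $\mathbf{G}$-subquotient $W'$ of $W$. Since $\Gamma$ acts semisimply on $W'_F$, there is a non-zero vector $w'$ in the dual of $W'_F$ on which $\Gamma$ acts by $\theta^{-1}$. The tensor $w \otimes w'$ is $\Gamma$-invariant, and hence $H$-invariant. So $H_F$ stabilizes $Fw$, and it is contained in the closure of $\Gamma$.

For (2), choose groups $\widetilde{H}_v \supset H_v$ as in Lemma \ref{LEM_Envelope}. Their equations have bounded degree, so their ultraproduct is Zariski closed in $\GL_n(L)$. It contains the ultraproduct of the $H_v$, and therefore $H(L)$. By \L o\'s's theorem, $H \subset \widetilde{H}_v$ for $\FU$-almost all $v$. For these $v$ we get $H^u \subset \widetilde{H}_v^u \subset H_v$.
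\end{proof}

\end{document}
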